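\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathbb U}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\op}{\mathrm{op}}
\newcommand{\no}[1]{\lVert #1\rVert}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\la}[1]{\langle #1\rangle}
\allowdisplaybreaks

\title[The tetrahedral Hilbert transform]{The tetrahedral Hilbert transform is bounded up to a power of $\log\log$}
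\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the three-dimensional simplex Hilbert transform, restricted to any $N$ dyadic scales, has norm at most $(\log N)^C$ throughout the strict local $L^2$ range. Earlier estimates lose a power of $N$. The theorem holds for Mikhlin multipliers on $\R^d$. It gives the same estimate for all trilinear Hilbert transforms in all dimensions, uniformly in their matrix parameters and with no non-degeneracy assumption, and for the maximally modulated triangular Hilbert transform. The main step embeds the singular integral in a time-ordered product of orthogonal operators, which reduces the problem to inputs of low rank.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\ge1$. For $x=(x_0,x_1,x_2,x_3)\in(\R^d)^4$, let $x_{\hat\jmath}$ be the triple obtained by deleting $x_j$. To a symbol $m$ on $\R^d$ with inverse Fourier transform $K$ we attach the tetrahedral form
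\[
\Lambda_m(F_0,F_1,F_2,F_3)=\int_{(\R^d)^4}\prod_{j=0}^3F_j(x_{\hat\jmath})\,K(x_0+x_1+x_2+x_3)\,dx .
\]
For $d=1$ and $K(t)=1/t$, this is the simplex Hilbert transform of degree three. Degrees one and two are the classical and the triangular Hilbert transform. The form is conjectured to be bounded. If $m$ lives on $N$ dyadic scales, then H\"older's inequality gives a bound of order $N$. We replace $N$ by a power of $\log N$.

\begin{theorem}\label{main}
There are an absolute constant $C_0$ and an integer $\kappa=\kappa(d)$ with the following property. Let
\begin{equation}\label{e:range}
\frac1{p_0}+\frac1{p_1}+\frac1{p_2}+\frac1{p_3}=1,\qquad 2<p_0,p_1,p_2,p_3<\infty .
\end{equation}
Let $N\ge2$, and let $m$ be smooth, supported in a union of $N$ annuli of the form $\{2^k\le|\xi|\le2^{k+1}\}$, and such that $|\partial^\gamma m(\xi)|\le|\xi|^{-|\gamma|}$ for $|\gamma|\le\kappa$. Then
\[
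|\Lambda_m(F_0,F_1,F_2,F_3)|\le C(\log N)^{C_0}\prod_{j=0}^3\no{F_j}_{p_j},
\]
where $C$ depends only on $d$ and the exponents.
\end{theorem}

A sharp truncation of $1/t$ differs from a smooth frequency truncation by a kernel of bounded $L^1$ norm. Hence for $d=1$ and $R\ge 16r$,
\begin{equation}\label{e:loglog}
\Big|\int_{r<|x_0+\dots+x_3|<R}\frac{\prod_{j}F_j(x_{\hat\jmath})}{x_0+\dots+x_3}\,dx\Big|
\le C\Big(\log\log\frac Rr\Big)^{C_0}\prod_{j=0}^3\no{F_j}_{p_j}.
\end{equation}
We do not remove the remaining factor, so the boundedness conjecture itself stays open.

The interest of the tetrahedral form lies in the uniform estimates it contains.

\begin{corollary}\label{c:uniform}
Let $m$, $K$ and $p_j$ be as in Theorem~\ref{main}. Let $T_0,\dots,T_3$ be commuting, jointly measurable, measure preserving actions of $\R^d$ on a $\sigma$-finite measure space $X$. Then
\begin{equation}\label{e:actions}
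\Big|\int_X\int_{\R^d}\prod_{j=0}^3f_j(T_j^tz)K(t)\,dt\,dz\Big|\le C(\log N)^{C_0}\prod_{j=0}^3\no{f_j}_{p_j}.
\end{equation}
Moreover, for $2<p_1,p_2<\infty$ and $1/p=1/p_1+1/p_2$,
\begin{equation}\label{e:carleson}
\Big\lVert\sup_{\xi\in\R^d}\Big|\int f_1(T_1^tz)f_2(T_2^tz)e^{i\xi\cdot t}K(t)\,dt\Big|\Big\rVert_{p}\le C(\log N)^{C_0}\no{f_1}_{p_1}\no{f_2}_{p_2}.
\end{equation}
The constants do not depend on the actions.
\end{corollary}

With $T_j^tz=z+M_jt$, inequality \eqref{e:actions} concerns the trilinear Hilbert transform, the trilinear Beurling transform and their relatives. It is uniform over all matrices $M_0,\dots,M_3$. Inequality \eqref{e:carleson} contains the bilinear Hilbert--Carleson operator with linear phase, a resonant case left out of \cite{BBLV}.

There is also a consequence in which all scales are present and nothing is lost. The conjecture asks for its analogue at $q=1$.

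\begin{corollary}\label{c:lq}
Let $\psi$ be smooth and compactly supported in $\R^d\setminus\{0\}$. For exponents as in \eqref{e:range} and every $q>1$,
\[
\Big(\sum_{k\in\Z}|\Lambda_{\psi(2^k\cdot)}(F_0,F_1,F_2,F_3)|^q\Big)^{1/q}\le C\prod_{j=0}^3\no{F_j}_{p_j}.
\]
\end{corollary}

Finally, let $\Lambda_m^{(n)}$ be the simplex form with $n+1$ variables and $n+1$ functions.

\begin{corollary}\label{c:higher}
Let $n\ge3$, and let $m$ be as in Theorem~\ref{main} with $\kappa=\kappa(d,n)$ large enough. Then
\[
|\Lambda^{(n)}_m(F_0,\dots,F_n)|\le CN^{1-2^{3-n}}(\log N)^{C_0}\prod_{j=0}^n\no{F_j}_{n+1}.
\]
\end{corollary}

We turn to earlier work. The bilinear Hilbert transform was bounded by Lacey and Thiele \cite{LT}, and uniformly in its parameter in \cite{Th,GL}. Fraccaroli, Saari and Thiele \cite{FST} proved uniform bounds on $\R^d$ under a quasiconformality assumption on the matrices. They name the triangular Hilbert transform \cite{KTZ} as the obstacle to full uniformity, and they raise the question of higher multilinearity. Their paper is our starting point. The tetrahedral form is the first object in which both difficulties occur together.

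Each difficulty has recently been overcome separately. OpenAI bounded the triangular Hilbert transform at the symmetric point \cite{OA1}, and the trilinear Hilbert transform with the slopes $1,2,3$ \cite{OA2}. Hu \cite{Hu} extended the range of the latter. For those slopes, \cite{OA2,Hu} are stronger than \eqref{e:actions}, but they do not give uniformity in the slopes. A curved variant of the tetrahedral form is treated in \cite{DFR}. For the flat simplex forms, Zorin-Kranich \cite{ZK} proved the bound $o(N)$, following Tao \cite{Tao}. Durcik, Kova\v c and Thiele \cite{DKT} improved it to $N^{1-2^{1-n}}$, which is $N^{3/4}$ for the tetrahedron. Their Cauchy--Schwarz step halves the saving with each degree, so it cannot go below $N^{1/2}$ even when it starts from a bounded triangular form.

Our proof uses neither time-frequency analysis nor inverse theorems for Gowers norms. Rename the variables $u,v,s,t$ and regard the form as a linear operator between $F(u,v,s)$ and $G(u,v,t)$. If $F$ has low rank as a matrix in $(u,v)$, then a singular value decomposition turns the tetrahedron into a triangle. To control that triangle we use a convex spectral function of a row of matrices, an idea that we attribute to \cite{OA1}. The variant we need is proved here in full.

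A general input is not of low rank. A weak regularity argument in the spirit of \cite{FK}, combined with the Rademacher--Menshov decomposition, only makes it a long sum of low rank functions with arbitrary coefficients $w_i(u,v)$. The triangle inequality would then lose a power of $N$. The new idea is a way to pay only the logarithm of this loss. We realize the operator as the derivative at $\theta=0$ of a time-ordered product $U(\theta)$ of orthogonal operators commuting with every $w_i$. The low rank estimate shows that $U(\theta)F$ is extremely close to a polynomial of logarithmic degree in $\theta$. Orthogonality bounds this polynomial, and Markov's inequality bounds its derivative. Ordered products of this kind are familiar from nonlinear Fourier analysis \cite{TT}, and recovering a sum from a product of exponentials is reminiscent of \cite{SBT}.

Section~\ref{s:outline} divides the argument into five propositions. They are proved in Sections~\ref{s:factor}--\ref{s:local}, starting from the innermost one. Section~\ref{s:main} derives Theorem~\ref{main} and the corollaries.

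\section{Outline of the proof}\label{s:outline}

Fix integers $N=2^L\ge2$ and $D\ge2$, and powers of two $1=\ell_0>\ell_1>\dots>\ell_N$. Let $\U=[0,1)^d$, and let $\D_k$ be the set of dyadic subcubes of $\U$ of side $\ell_k$. A product of two cubes of $\D_k$ is a \emph{square} of generation $k$, and a product of four is a \emph{box}. For each $I\in\D_k$ with $k<N$, fix $h_I\colon I\to\{-1,1\}$ that has mean zero and is constant on the cubes of $\D_{k+1}$, and extend it by zero. Averages are written $\E$. Function spaces over a cube or a product of cubes always carry the normalized measure.

The letter $M$ denotes a power of two with $M\ge DN$. We write $a\lessapprox b$ if $a\le(D\log_2M)^Cb$ with an absolute constant $C$. This relation does not change if $\log_2M$ is replaced by a fixed multiple or power of itself. Until Section~\ref{s:main}, all scalars are real.

\begin{definition}[Thin family]
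A family $\Q$ of boxes of generations less than $N$ is thin if it contains all ancestors of its members, and if prescribing any three of the four factors leaves at most $D$ members of $\Q$.
\end{definition}

Fix a thin family $\Q$, with generations $\Q_k$, and functions $A(u,s,t)$ and $B(v,s,t)$ on $\U^3$ bounded by $1$. We always write $Q=I\times J\times S\times T$. Note that $\sum_{Q\in\Q}|I|^3\le DN$. Put
\[
\lambda_Q(F,G)=\E_{(u,v,s,t)\in Q}\,h_I(u)h_J(v)h_S(s)h_T(t)\,F(u,v,s)G(u,v,t)A(u,s,t)B(v,s,t).
\]
Theorem~\ref{main} will follow from a local estimate.

\begin{proposition}[Local estimate]\label{p:local}
If $|F|,|G|\le1$, then
\[
\sum_{Q\in\Q}|I|^3|\lambda_Q(F,G)|\lessapprox\no F_2\no G_2+M^{-1}.
\]
\end{proposition}

The sum is finite. By approximation we therefore assume, until Section~\ref{s:main}, that all functions are dyadic step functions. Given numbers $|\epsilon_Q|\le1$, define
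\[
\Delta_kF(u,v,t)=\sum_{Q\in\Q_k}\epsilon_Qh_I(u)h_J(v)h_T(t)\,\E_{s\in S}[h_SABF].
\]
Then $\la{\Delta_kF,G}=\sum_{Q\in\Q_k}\epsilon_Q|I|^3\lambda_Q(F,G)$ and $\no{\Delta_k}_\op\le D$. Exchanging $s$ and $t$ exchanges $\Delta_k$ with its adjoint, so every statement below has a symmetric counterpart. Proposition~\ref{p:local} reduces to the case in which $F$ is built from a dictionary that does not depend on the scale.

\begin{proposition}[Fixed dictionary]\label{p:static}
Let $F=\sum_iw_i(u,v)a_i(u,s)b_i(v,s)$ be a finite sum with $|a_i|,|b_i|\le1$ and $\sum_i\no{w_i}_\infty\le M$. Then
\[
\Big\lVert\sum_{k<N}\Delta_kF\Big\rVert_2\lessapprox\no F_2+M^{-1}.
\]
\end{proposition}

Its proof removes the coefficients $w_i$, at the price of inputs that vary with the generation. If $2^i$ is the largest power of two dividing $k\ge1$, let $k^\pm=k\pm2^i$. Put $0^-=-1$ and $0^+=N$. Every object with index $-1$ is zero. The \emph{chain} of $l$ consists of $l,l^-,l^{--},\dots,0$. It has at most $L+1$ elements, and for $l<N$ it equals $\{k:k\le l<k^+\}$. For a sequence $f=(f_k)_{0\le k\le N}$ in a Hilbert space, let
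\[
\tn f^2=\sum_k\no{f_k-f_{k^-}}^2 .
\]

\begin{definition}[Complexity]
For a function $\phi$ on a square, let $\gamma(\phi)$ be the infimum of $\sup|a|\sup|b|$ over all representations $\phi(u,v)=\la{a(u),b(v)}$ with Hilbert space valued $a,b$. For a function $f$ on $\U^3$, let $\gamma_k(f)$ be the supremum of $\gamma(f(\cdot,\cdot,s)|_R)$ over $s\in\U$ and squares $R$ of generation $k$.
\end{definition}

The quantity $\gamma$ is a norm. It dominates the supremum of $\phi$ and the trace norm of the operator with kernel $\phi$. It does not increase under restriction, or under multiplication by a function of one variable bounded by $1$.

\begin{proposition}[Low rank inputs]\label{p:lowrank}
If $\gamma_k(f_k)\le M$ and $|g_k|\le M$ for all $k$, then
\[
\sum_{k<N}\sum_{Q\in\Q_k}|I|^3|\lambda_Q(f_k,g_k)|\lessapprox\tn f^2+\tn g^2+M^{-1}.
\]
\end{proposition}

This rests on two statements about matrices that change slowly with the scale.

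\begin{definition}[Forest, process]
Let $r\in\{2,3\}$. A forest in $r$ variables is a finite set of nodes. Each node $q$ has a generation $k(q)<N$ and cubes $I^1_q,\dots,I^r_q\in\D_{k(q)}$. If $k(q)\ge1$, it has a parent $q^-$ of generation $k(q)^-$ with $I^i_{q^-}\supset I^i_q$ for all $i$. Prescribing any two of the $r$ cubes leaves at most $D$ nodes. We put $|q|=|I_q^1|^2$.

A process $X$ assigns to each node a Hilbert space valued function $X_q$ on one of its cubes, or on a product of two, in the same positions for all nodes. Its pieces are the functions $X^q=X_q-X_{q^-}$ on the domain of $X_q$, with $X^q=X_q$ in generation zero. We put
\[
\tn X^2=\sum_q|q|\,\no{X^q}_2^2 .
\]
\end{definition}

A \emph{matrix process} takes its values among the finite rank operators from $\HH'$ to $\HH$, with the Hilbert--Schmidt norm, where $\HH,\HH'$ are separable Hilbert spaces. A function on $I\times J$ is then the kernel of a finite rank operator $L^2(J;\HH')\to L^2(I;\HH)$. A function on $I$ is an operator $\HH'\to L^2(I;\HH)$. In both cases $\no{\cdot}_2$ is at once the $L^2$ norm of the function and the Hilbert--Schmidt norm of the operator. We call a process \emph{$M$-bounded} if all its pointwise values have norm at most $M$.

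\begin{proposition}[Triangles]\label{p:triangle}
On a forest in three variables, let
\[
X_q^{(i)}\colon L^2(I_q^{i+1};\HH_{i+1})\to L^2(I^i_q;\HH_i),\qquad i\in\Z/3\Z,
\]
be $M$-bounded matrix processes with $\no{X^{(i)}_q}_\op\le4$. Then
\[
\sum_q|q|\,\big|\tr\big(h_{I^1_q}X^{(1)}_qh_{I^2_q}X^{(2)}_qh_{I^3_q}X^{(3)}_q\big)\big|\lessapprox\sum_i\tn{X^{(i)}}^2+M^{-1}.
\]
\end{proposition}

\begin{proposition}[Factorization]\label{p:factor}
On a forest in two variables with squares $R_q=I_q\times J_q$, let $X_q\colon L^2(J_q;\HH')\to L^2(I_q;\HH)$ be an $M$-bounded matrix process. For each power of two $\nu\ge M^{-1}$ there are $M^6$-bounded matrix processes
\[
\alpha_{\nu,q}\colon\ell^2\to L^2(I_q;\HH),\qquad\beta_{\nu,q}\colon\ell^2\to L^2(J_q;\HH')
\]
with the following properties, where $X_{\nu,q}=\nu\,\alpha_{\nu,q}\beta_{\nu,q}^*$.
\begin{enumerate}
\item[(i)] $\alpha_{\nu,q}$ and $\beta_{\nu,q}$ have operator norm at most $2$, and they vanish if $\nu\ge2\no{X_q}_\op$.
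\item[(ii)] $\nu\tn{\alpha_\nu}+\nu\tn{\beta_\nu}+\tn{X_\nu}\lessapprox\tn X+M^{-1}$.
\item[(iii)] $\sum_{\mu\ge\nu}X_{\mu,q}$ is a contraction times $X_q$, and it differs from $X_q$ by at most $2\nu$ in operator norm.
\end{enumerate}
\end{proposition}

By (i), only $O(\log M)$ levels $\nu$ occur.

\subsection*{Auxiliary facts}
We use the following facts from matrix analysis, see \cite{Bh}. The function $x/(1+x)$ is operator monotone on $[0,\infty)$. If $\phi$ is convex and increasing with $\phi(0)=0$, then $\tr\phi$ is convex and increasing on positive operators of finite rank, and $\tr\phi(W^*W)=\tr\phi(WW^*)$. A Lipschitz function acts on self-adjoint operators with the same Lipschitz constant in the Hilbert--Schmidt norm. The next lemma will serve as a regularity lemma on two occasions.

\begin{lemma}\label{l:reg}
Let $0\le P_0\le\dots\le P_{N-1}$ be bounded operators, let $\delta>0$, and put $\Pi_k=P_k(\delta^2+P_k)^{-1}$. Then $\no{P_k^{1/2}(1-\Pi_k)}_\op\le\delta$. If $k^-\le a_k\le b_k<k^+$ for all $k$, then
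\[
\sum_{k<N}\no{(\Pi_{b_k}-\Pi_{a_k})f}^2\le(L+1)\no f^2 .
\]
\end{lemma}

\begin{proof}
The first claim follows from the spectral theorem. By operator monotonicity $0\le\Pi_{b_k}-\Pi_{a_k}\le1$, so the $k$th term is at most $\la{(\Pi_{b_k}-\Pi_{a_k})f,f}$. The intervals $[k^-,k^+]$ fall into $L+1$ families of non-overlapping intervals, according to their length. Each family contributes at most $\no f^2$ by telescoping.
\end{proof}

\section{Proof of Proposition~\ref{p:factor}. Factorization}\label{s:factor}

We begin with an entropy estimate. Let $Y$ be an $M$-bounded matrix process on the squares of a forest in two variables. For a square $R=I\times J$ of generation at most $N$, let $W_R$ be the row operator formed by the pieces $Y^p|_R$ of all nodes $p$ with $R_p\supset R$. It maps a direct sum of at most $DN$ copies of $L^2(J;\HH')$ into $L^2(I;\HH)$. Since $Y_q$ is the sum of at most $L+1$ of these pieces,
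\begin{equation}\label{e:row}
Y_qY_q^*\le(L+1)W_{R_q}W_{R_q}^* .
\end{equation}
For $I'\subset I$, let $\rho_{I'}\colon L^2(I;\HH)\to L^2(I';\HH)$ be the restriction map, and put $\Sigma_{R,I'}=(\rho_{I'}W_R)^*(\rho_{I'}W_R)$ and $\Sigma_R=W_R^*W_R$.

\begin{lemma}\label{l:entropy}
Let $M^{-20}\le\tau\le1$. There are numbers $0\le e_0\le\dots\le e_N\lessapprox\tn Y^2$ with the following property. Let $k<k'$, and for each square $R=I\times J$ of generation $k$, partition $I$ into sets $I'$ that are unions of cubes of $\D_{k'}$. Then
\[
\sum_R\sum_{I'}|I'||J|\,\big\lVert\sqrt{\tau+\Sigma_{R,I'}}-\sqrt{\tau+\Sigma_R}\big\rVert_2^2\le e_{k'}-e_k .
\]
\end{lemma}

\begin{proof}
Let $\phi(x)=(x+\tau)\log(1+x/\tau)-x$. This function is convex and increasing, and $0\le\phi(x)\le x\log(1+x/\tau)$. Let $e_k=\sum_R|R|\tr\phi(\Sigma_R)$, summed over the squares of generation $k$. In generation $N$ we have $\sum_R|R|\tr\Sigma_R=\tn Y^2$, and $\no{\Sigma_R}_\op\le4M^3$. Hence $e_N\lessapprox\tn Y^2$.

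From $a\log(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$, by expanding in eigenbases of two positive operators $\Sigma$ and $\Sigma'$, we obtain Klein's inequality in the form
\[
\tr\big(\phi(\Sigma')-\phi(\Sigma)-\phi'(\Sigma)(\Sigma'-\Sigma)\big)\ge\no{\sqrt{\tau+\Sigma'}-\sqrt{\tau+\Sigma}}_2^2 .
\]
The operators $\Sigma_{R,I'}$ average to $\Sigma_R$. So the left side in the lemma is at most
\[
\sum_R\sum_{I'}|I'||J|\tr\phi(\Sigma_{R,I'})-e_k .
\]
We pass from the double sum to $e_{k'}$ in three steps. First split the sets $I'$ into cubes of $\D_{k'}$, which writes each $W^*W$ as an average. Then split $J$, which writes each $WW^*$ as an average. Finally append the pieces of the generations in $(k,k']$, which increases $WW^*$. By convexity and monotonicity, no step decreases the sum.
\end{proof}

We now prove the proposition. Put $\Xi=\tn X^2+M^{-2}$.

\subsection*{Low rank approximation}
For $R=I\times J$, let $C_R$ be the row operator formed by the kernels $X_p|_{I\times J_p}$ with $R_p\supset R$. On $L^2(I;\HH)$ define $P_R=C_RC_R^*$ and $\Pi_R=P_R(M^{-2}+P_R)^{-1}$. Set
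\[
Y_q=\Pi_{R_q}X_q .
\]
Since $X_qX_q^*\le P_{R_q}$, Lemma~\ref{l:reg} gives $\no{X_q-Y_q}_\op\le M^{-1}$.

Fix $v$, and let $J\in\D_k$ contain $v$. The direct sum of the operators $P_{I\times J}$ over $I\in\D_k$ has the quadratic form
\[
f\mapsto\sum_{I\in\D_k}|I|\sum_{p:\,R_p\supset I\times J}\E_{v'\in J_p}\big|\E_{u\in I}X_p(u,v')^*f(u)\big|^2
\]
on $L^2(\U;\HH)$. By Jensen's inequality it increases with $k$. As functions on $R_q$,
\[
Y_q-Y_{q^-}=\Pi_{R_q}X^q+\sum_p\big(\Pi_{R_q}X^p-\Pi_{R_{q^-}}X^p\big),
\]
where $p$ runs over $q^-,q^{--},\dots$. Apply the Cauchy--Schwarz inequality in $p$. Then, for fixed $p$, apply Lemma~\ref{l:reg} to the columns of $X^p$, with $a_k=k^-$ and $b_k=k$. Each square carries at most $D$ nodes, so we obtain $\tn Y\lessapprox\tn X$.

The identity $Y_q=C_R\cdot C_R^*(M^{-2}+P_R)^{-1}X_q$, with $R=R_q$, factors the kernel as $Y_q(u,v)=a(u)b(v)$. Here $a(u)$ and $b(v)$ have Hilbert--Schmidt norm at most $M^2$, because $\no{C_R^*(M^{-2}+P_R)^{-1}}_\op\le M$. Therefore $Y$ is $M^4$-bounded, and every restriction of $Y_q$ to a product set has trace norm at most $M^4$.

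\subsection*{Restriction is almost a rotation}
Form the operators $W_R$ for $Y$. Their restrictions have trace norm at most $2M^5$. For positive $\Sigma$ of finite rank,
\[
\no{\sqrt\Sigma+\sqrt\tau-\sqrt{\tau+\Sigma}}_2^2\le\sqrt\tau\,\tr\sqrt\Sigma .
\]
With $\tau=M^{-20}$, we can thus drop $\tau$ from each squared norm in Lemma~\ref{l:entropy} at the cost of a constant factor and an error $O(M^{-5})$.

Let $W,W'$ be finite rank operators with a common domain and infinite-dimensional separable targets. Extend their polar factors to isometries on a finite-dimensional space containing both supports. This gives an orthogonal map $V$ between the targets with $\no{W'-VW}_2=\no{\,|W'|-|W|\,}_2$. Let $V_{R,I'}$ be such a map for $W_R$ and $\rho_{I'}W_R$. Since $\sum_{1\le k<N}(e_k-e_{k^-})\le Le_N$, Lemma~\ref{l:entropy} yields
\begin{equation}\label{e:rot}
\sum_{1\le k<N}\ \sum_{\substack{R=I\times J\\ I,J\in\D_{k^-}}}\ \sum_{\substack{I'\in\D_k\\ I'\subset I}}|I'||J|\,\no{(\rho_{I'}-V_{R,I'})W_R}_2^2\lessapprox\Xi .
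\end{equation}
The adjoint process gives orthogonal maps $V'_{R,J'}$ in the second variable, with the same estimate.

For a node $q$ with a parent, abbreviate $\rho=\rho_{I_q}$, $\rho'=\rho_{J_q}$, $V=V_{R_{q^-},I_q}$ and $V'=V'_{R_{q^-},J_q}$. Let $Z$ be a process such that $Z_pZ_p^*\le Y_pY_p^*$ and $Z_p^*Z_p\le Y_p^*Y_p$ for all $p$. We claim that
\begin{equation}\label{e:rot2}
\sum_{q:\,k(q)\ge1}|q|\Big(\no{(\rho-V)Z_{q^-}}_2^2+\no{(\rho'-V')Z_{q^-}^*}_2^2+\no{\rho Z_{q^-}\rho'^*-VZ_{q^-}V'^*}_2^2\Big)\lessapprox\Xi .
\end{equation}
Up to a factor $D$, we may sum instead over all nodes $p$ in the role of $q^-$, and over all squares $I'\times J'\subset R_p$ of generations $k$ with $k^-=k(p)$. The first two terms are then bounded by \eqref{e:row}, \eqref{e:rot} and their adjoint versions. For the third, write
\[
\rho Z_p\rho'^*-VZ_pV'^*=(\rho-V)Z_p\rho'^*+VZ_p(\rho'-V')^* .
\]
Multiplication by $\rho'^*$ on the right restricts a kernel to $v\in J'$. As $V$ does not depend on $J'$, the average over $J'$ of $\no{(\rho-V)Z_p\rho'^*}_2^2$ is $\no{(\rho-V)Z_p}_2^2$. This proves \eqref{e:rot2}.

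\subsection*{The factors}
Let $\chi(x)=\cos(\frac\pi2\log_2x)$ and $\psi(x)=\sqrt{2x}\,\chi(x)$ on $[\frac12,2]$, and let both vanish elsewhere. Then $\sum_{\nu\in2^\Z}\chi(x/\nu)^2=1$ for $x>0$. The function $\psi$ is Lipschitz, and $0\le\psi(x)\le2\min(1,|x|)$. On $L^2(I_q;\HH)\oplus L^2(J_q;\HH')$ consider
\[
H_q=\begin{pmatrix}0&Y_q\\ Y_q^*&0\end{pmatrix}.
\]
Choose orthogonal maps $O_q$ from $\ell^2$ onto this space, arbitrarily in generation zero and by $O_q=\mathbf VO_{q^-}$ afterwards, where $\mathbf V=V\oplus V'$. Define
\[
\begin{pmatrix}\alpha_{\nu,q}\\ \beta_{\nu,q}\end{pmatrix}=\psi(H_q/\nu)\,O_q .
\]
Property (i) is clear. Since $\psi(H_q/\nu)$ equals $H_q$ times an operator of norm at most $2/\nu$, the factors are $2M^5$-bounded. The operator $X_{\nu,q}$ is the upper right block of $\nu\psi(H_q/\nu)^2$. It arises from $Y_q$ by replacing each singular value $\sigma$ with $\sigma\chi(\sigma/\nu)^2$. Together with $\no{X_q-Y_q}_\op\le M^{-1}$, this gives (iii).

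The kernel of $\rho Y_{q^-}\rho'^*$ is $Y_{q^-}|_{R_q}$. So \eqref{e:rot2} with $Z=Y$, and $\tn Y^2\lessapprox\Xi$, imply
\begin{equation}\label{e:H}
\sum_{q:\,k(q)\ge1}|q|\,\no{H_q-\mathbf VH_{q^-}\mathbf V^*}_2^2\lessapprox\Xi .
\end{equation}
The piece of the pair $(\alpha_\nu,\beta_\nu)$ at $q$ is
\[
\big[\psi(H_q/\nu)-\psi(\mathbf VH_{q^-}\mathbf V^*/\nu)\big]O_q+\big(\mathbf V-\rho\oplus\rho'\big)\psi(H_{q^-}/\nu)O_{q^-}.
\]
The first term is controlled by the Lipschitz estimate and \eqref{e:H}, and the second by \eqref{e:rot2}, each with a factor $C/\nu$. In generation zero, $\no{\psi(H_q/\nu)}_2\le2\no{H_q}_2/\nu$. This proves (ii) for $\alpha_\nu$ and $\beta_\nu$.

The function $\nu\psi(\cdot/\nu)^2$ is Lipschitz uniformly in $\nu$, so \eqref{e:H} controls $X_{\nu,q}-VX_{\nu,q^-}V'^*$. Estimate \eqref{e:rot2} with $Z=X_\nu$ then gives $\tn{X_\nu}^2\lessapprox\Xi$. \qed

\section{Proof of Proposition~\ref{p:triangle}. Triangles}\label{s:triangle}

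The cancellation of the functions $h_I$ enters through a Bessel inequality.

\begin{lemma}\label{l:bessel}
On a forest in two variables, let $\alpha_q,\beta_q\colon\ell^2\to L^2(I_q;\HH)$ be $M$-bounded matrix processes of operator norm at most $2$. Then
\[
\sum_q|q|\,\no{\beta_q^*h_{I_q}\alpha_q}_2^2\lessapprox\tn\alpha^2+\tn\beta^2 .
\]
\end{lemma}

\begin{proof}
Regard the row $Y_q=(\alpha_q,\beta_q)$ as a kernel on $R_q$ that does not depend on $v$. Fix $q$ and write $W=W_{R_q}$, $\Sigma=W^*W$, $h=h_{I_q}$ and $Z=W(1+\Sigma)^{-1/2}$. We have $Y_qY_q^*=\alpha_q\alpha_q^*+\beta_q\beta_q^*\le8$. By \eqref{e:row} and operator monotonicity,
\[
Y_qY_q^*\le9\,Y_qY_q^*(1+Y_qY_q^*)^{-1}\le9(L+1)ZZ^* .
\]
Hence $\no{\beta_q^*h\alpha_q}_2\le9(L+1)\no{Z^*hZ}_2$.

The two halves $I'=\{h=\pm1\}$ of $I_q$ have $\Sigma_{R_q,I'}=W^*(1\pm h)W$. Put $a_\pm=(1+W^*(1\pm h)W)^{1/2}$. Then
\[
2W^*hW=(a_+-a_-)a_++a_-(a_+-a_-),\qquad a_\pm^2\le2(1+\Sigma).
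\]
It follows that $\no{Z^*hZ}_2\le\sqrt2\,\no{a_+-a_-}_2$. Now apply Lemma~\ref{l:entropy} with $\tau=1$ and $k'=k+1$, and sum over $k$.
\end{proof}

Let $\Xi$ be the right side in Proposition~\ref{p:triangle}. Apply Proposition~\ref{p:factor} to each $X^{(i)}$, with $M^4$ in place of $M$. By (iii), replacing the three operators by the sums of their levels changes each trace by $O(M^{-4}M^2)$. Since $\sum_q|q|\le M$, this error is acceptable. By (i), there are $O(\log M)$ levels, all at most $8$. It suffices to treat one triple of levels $(\nu_1,\nu_2,\nu_3)$. By cyclicity we assume that $\nu_1$ is the largest.

Denote the corresponding factors by $\alpha^{(i)},\beta^{(i)}$, and put
\[
\Gamma^{(i)}_q=(\beta^{(i)}_q)^*\,h_{I_q^{i+1}}\,\alpha_q^{(i+1)} .
\]
The trace to be estimated is $\nu_1\nu_2\nu_3\tr(\Gamma^{(1)}_q\Gamma^{(2)}_q\Gamma^{(3)}_q)$. Lemma~\ref{l:bessel} and (ii) give
\[
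\sum_q|q|\,\no{\Gamma_q^{(1)}}_2^2\lessapprox\nu_2^{-2}\,\Xi,\qquad
\sum_q|q|\,\no{\Gamma_q^{(3)}}_2^2\lessapprox\nu_3^{-2}\,\Xi .
\]
Moreover $\no{\Gamma_q^{(2)}}_\op\le4$. By the Cauchy--Schwarz inequality, this triple contributes $\lessapprox\nu_1\Xi\le8\,\Xi$. \qed

\section{Proof of Proposition~\ref{p:lowrank}. Low rank inputs}\label{s:lowrank}

Let $\Xi=\tn f^2+\tn g^2+M^{-1}$. All squares of generations less than $N$ form a forest. For each $s$, the restrictions $f_R$ of $f_k(\cdot,\cdot,s)$ to the squares $R$ of generation $k$ form a scalar matrix process on it. The integral in $s$ of its squared norm is at most $\tn f^2$. Apply Proposition~\ref{p:factor} with $M^3$ in place of $M$, separately for each of the finitely many distinct processes. We obtain
\[
f_{\nu,R}(u,v,s)=\nu\,\alpha_{\nu,R}(u,s)\beta_{\nu,R}(v,s)^*,
\]
where $\alpha_{\nu,R}(u,s)$ and $\beta_{\nu,R}(v,s)$ are row vectors. Decompose $g$ in the same way for each $t$. All nonzero levels lie in $[M^{-3},2M]$. Put
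\[
g_{\le\nu}=g-\sum_{\mu>\nu}g_\mu,\qquad f_{<\nu}=f-\sum_{\mu\ge\nu}f_\mu,
\]
and let $f_\circ$ and $g_\circ$ be what remains after all levels are subtracted. Then
\begin{equation}\label{e:levels}
\lambda_Q(f,g)=\sum_\nu\lambda_Q(f_\nu,g_{\le\nu})+\sum_\nu\lambda_Q(f_{<\nu},g_\nu)+\lambda_Q(f_\circ,g_\circ),
\end{equation}
where every process is evaluated at $R=I\times J$.

For fixed $s$ and $t$, property (iii) shows that $f_\circ$ has trace norm at most $2M$, and that $g_\circ$ has operator norm at most $2M^{-3}$. The functions $h_IA$ and $h_JB$ act as multiplication operators of norm at most $1$. So the last term in \eqref{e:levels} is at most $4M^{-2}$ in absolute value, and its total contribution is at most $4M^{-1}$.

Consider a term of the first sum. Fix $t$. The boxes $Q\in\Q$ with $t\in T$, equipped with the cubes $(I,S,J)$, form a forest in three variables, because $\Q$ is thin. On this forest define
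\begin{align*}
X_Q^{(1)}(u,s)&=A(u,s,t)\,\alpha_{\nu,R}(u,s),\\
X_Q^{(2)}(s,v)&=B(v,s,t)\,\beta_{\nu,R}(v,s)^*,\\
X_Q^{(3)}(v,u)&=\nu^{-1}g_{\le\nu,R}(u,v,t).
\end{align*}
The spaces involved are $L^2(I)$, $L^2(S;\ell^2)$ and $L^2(J)$. For $\varphi\in L^2(S;\ell^2)$, Minkowski's inequality and (i) give
\[
\no{X^{(1)}_Q\varphi}_{L^2(I)}\le\E_{s\in S}\no{\alpha_{\nu,R}(\cdot,s)\varphi(s)}_{L^2(I)}\le2\no\varphi_2 .
\]
The same holds for the adjoint of $X^{(2)}_Q$, and $\no{X_Q^{(3)}}_\op\le4$ by (iii). All three processes are $M^{50}$-bounded. Since $A$ and $B$ do not depend on the node, thinness and (ii) give
\[
\int_\U\sum_i\tn{X^{(i)}}^2\,dt\lessapprox\nu^{-2}\,\Xi .
\]
Proposition~\ref{p:triangle}, with $M^{50}$ in place of $M$, now yields
\[
\sum_Q|I|^3|\lambda_Q(f_\nu,g_{\le\nu})|
\le\nu^2\int_\U\sum_{Q:\,t\in T}|I|^2\big|\tr(h_IX^{(1)}_Qh_SX^{(2)}_Qh_JX^{(3)}_Q)\big|\,dt\lessapprox\Xi .
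\]
For the second sum in \eqref{e:levels}, fix $s$ and use the factors of $g_\nu$ in the same way. Summing over the $O(\log M)$ levels finishes the proof. \qed

\section{Proof of Proposition~\ref{p:static}. Orthogonal evolution}\label{s:static}

On $L^2(\U^3)\oplus L^2(\U^3)$ define the skew-adjoint operators
\[
\Omega_k(f,g)=(-\Delta_k^*g,\Delta_kf).
\]
They have norm at most $D$, and they commute with multiplication by every bounded function $w(u,v)$. Extend $\gamma_k$ to pairs by taking the maximum. On a square of generation $k$, and for a fixed third variable, each component of $\Omega_k\phi$ is a sum of at most $D$ averages of slices of $\phi$ multiplied by functions of $u$ and of $v$ bounded by $1$. Hence
\begin{equation}\label{e:gamma}
\gamma_k(\Omega_k\phi)\le D\gamma_k(\phi),\qquad\gamma_{k+1}(\phi)\le\gamma_k(\phi).
\end{equation}

\begin{lemma}\label{l:causal}
Let $\gamma_k(\phi_k)\le M$ for all $k$, and put $\psi_k=\sum_{l<k}\Omega_l\phi_l$ for $0\le k\le N$. Then
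\[
\tn\psi+\Big(\sum_{k<N}\no{\Omega_k\phi_k}^2\Big)^{1/2}\lessapprox\tn\phi+1 .
\]
\end{lemma}

\begin{proof}
Put $\psi^k=\psi_k-\psi_{k^-}$ for $1\le k\le N$, and $\xi_l=\sum_{k:\,k^-\le l<k}\psi^k$. Then
\[
\tn\psi^2=\sum_{l<N}\la{\Omega_l\phi_l,\xi_l}.
\]
The intervals $[k^-,k)$ are distinct dyadic subintervals of $[0,N)$. So $\xi_l$ has at most $L+1$ terms, and its components are bounded by $M^3$. The term $\psi^k$ survives in $\xi_l-\xi_{l^-}$ only if $l=k^-$ or $l^-=k^-$, which leaves at most $L+2$ values of $l$. Therefore $\tn\xi\lessapprox\tn\psi$.

Apply Proposition~\ref{p:lowrank} and its symmetric counterpart to $\phi/(\tn\phi+1)$ and $\xi/(\tn\xi+1)$. We get $\tn\psi^2\lessapprox(\tn\phi+1)(\tn\psi+1)$, which bounds $\tn\psi$. Finally, $\Omega_l\phi_l=\psi_{l+1}-\psi_l$ is a signed sum of at most $2L+2$ terms $\psi^k$, and each $\psi^k$ occurs for at most two values of $l$.
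\end{proof}

Consider the orthogonal operator
\[
U(\theta)=e^{\theta\Omega_{N-1}}\cdots e^{\theta\Omega_1}e^{\theta\Omega_0},\qquad\theta\in\R .
\]

\begin{lemma}\label{l:poly}
There are $r=O(\log M)$ and $1\le\Theta\lessapprox1$ with the following property. If $c=(a(u,s)b(v,s),0)$ with $|a|,|b|\le1$, and $p_c$ is the Taylor polynomial of degree $r$ of $U(\theta)c$ at the origin, then
\[
\no{U(\theta)c-p_c(\theta)}\le M^{-2}\qquad\text{for }|\theta|\le1/(2\Theta).
\]
\end{lemma}

\begin{proof}
Let $r$ be a large fixed multiple of $\log_2M$. Write
\[
e^{\theta\Omega_{k-1}}\cdots e^{\theta\Omega_0}c=\sum_{i\ge0}\theta^i\phi^{(i)}_k .
\]
Then $\phi_k^{(0)}=c$, and for $i\ge1$,
\[
\phi_k^{(i)}=\sum_{l<k}\Omega_l\zeta_l^{(i)},\qquad
\zeta^{(i)}_l=\sum_{j=1}^i\frac1{j!}\,\Omega_l^{j-1}\phi_l^{(i-j)},
\]
with $\Omega_N=0$. By \eqref{e:gamma} and comparison with the power series of $e^{\theta DN}$, we have $\gamma_k(\phi_k^{(i)})\le(DN)^i$. Thus for $i\le r$, both $\gamma_k(\phi^{(i)}_k)$ and $\gamma_k(\zeta_k^{(i)})$ are at most $M^{r+1}$. Let $\Theta_0\ge1$ be the constant in Lemma~\ref{l:causal} for the parameter $M^{r+1}$. As $\log M^{r+1}=O(\log^2M)$, we have $\Theta_0\lessapprox1$.

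Put $\Theta=C_1DL\Theta_0^2$ with a large absolute constant $C_1$. We show by induction that $\tn{\phi^{(i)}}\le\Theta^i$ for $i\le r$. This is clear for $i=0$. Every sequence satisfies $\tn\eta^2\le CL\sum_k\no{\eta_k}^2$. Using this for the terms with $j\ge2$, and then the square function bound of Lemma~\ref{l:causal}, we find
\[
\tn{\zeta^{(i)}}\le\Theta^{i-1}+C\sqrt L\sum_{j=2}^i\frac{D^{j-2}}{j!}\,\Theta_0(\Theta^{i-j}+1)\le C'\sqrt L\,\Theta_0\Theta^{i-1}.
\]
Another application of Lemma~\ref{l:causal} gives $\tn{\phi^{(i)}}\le\Theta^i$. In particular $\no{\phi_k^{(i)}}\le\sqrt{L+1}\,\Theta^i$.

Let $p_k(\theta)=\sum_{i\le r}\theta^i\phi_k^{(i)}$, so that $p_0=c$ and $p_N=p_c$. For $|\theta|\le1/(2\Theta)$,
\[
\no{e^{\theta\Omega_k}p_k(\theta)-p_{k+1}(\theta)}\le\sum_{i\le r}\sum_{j>r-i}|\theta|^{i+j}\frac{D^j}{j!}\no{\phi_k^{(i)}}\le3(r+1)\sqrt{L+1}\,2^{-r}.
\]
The later factors of $U(\theta)$ are orthogonal, so they do not amplify this defect. The total error is at most $N$ times the right side, which is below $M^{-2}$ by the choice of $r$.
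\end{proof}

Now let $F$ be as in Proposition~\ref{p:static}, put $c_i=(a_ib_i,0)$, and define
\[
p(\theta)=\sum_iw_i\,p_{c_i}(\theta).
\]
Since $U(\theta)$ commutes with each $w_i$, we have $U(\theta)(F,0)=\sum_iw_iU(\theta)c_i$. So $p$ is the Taylor polynomial of $U(\theta)(F,0)$, and
\[
p'(0)=\Big(0,\sum_k\Delta_kF\Big).
\]
Orthogonality and Lemma~\ref{l:poly} give
\[
\no{p(\theta)}\le\no F_2+M\cdot M^{-2}\qquad\text{for }|\theta|\le1/(2\Theta).
\]
Apply Markov's inequality for polynomials of degree $r$ to the inner product of $p$ with a unit vector. It yields $\no{p'(0)}\le2\Theta r^2(\no F_2+M^{-1})$. \qed

\section{Proof of Proposition~\ref{p:local}. Freezing the dictionary}\label{s:local}

Let $\epsilon_Q$ be the sign of $\lambda_Q(F,G)$. The sum to be estimated is then $\sum_l\la{\Delta_lF,G}$. Put $c_{Q,t}(u,v,s)=h_S(s)A(u,s,t)B(v,s,t)$. Define an operator $P_k$ on $L^2(\U^3)$ as follows. On a product $I'\times J'\times S'$ of cubes of $\D_k$, let
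\[
P_k\phi(u,v,s)=\sum_{Q}\E_{t\in T}\Big[c_{Q,t}(u,v,s)\,\E_{s'\in S'}(c_{Q,t}\phi)(u,v,s')\Big],
\]
where the sum is over the at most $DN$ boxes $Q\in\Q$ with $I\times J\times S\supset I'\times J'\times S'$. These operators are positive, and they increase with $k$ by Jensen's inequality. By thinness,
\[
\no{\Delta_l\phi}_2^2\le D\la{P_k\phi,\phi}\qquad\text{for }l\le k .
\]
Let $F_k=P_k(M^{-4}+P_k)^{-1}F$, and define $G_k$ symmetrically. These functions have $L^2$ norm at most $1$. Lemma~\ref{l:reg} gives
\begin{equation}\label{e:unif}
\no{\Delta_l(F-F_k)}_2+\no{\Delta_l^*(G-G_k)}_2\le2\sqrt D\,M^{-2}\qquad\text{for }l\le k.
\end{equation}

The operator $P_k$ acts separately on each fiber $\{(u,v)\}\times S'$. Hence $\phi=(M^{-4}+P_k)^{-1}F$ has $L^2$ norm at most $M^4$ on every such fiber. So on $I'\times J'\times S'$, the function $F_k=P_k\phi$ has the form required in Proposition~\ref{p:static}, with $\sum_i\no{w_i}_\infty\le M^5$. The same holds for $F^k=F_k-F_{k^-}$, with the bound $M^6$.

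For each box of $\Q_k$, consider the boxes of $\Q$ inside it whose generations lie in $[k,k^+)$. After rescaling they form a thin family, to which we apply Proposition~\ref{p:static} with the parameter $M^6$. Square the estimate and sum over $\Q_k$, using thinness. The result is
\begin{equation}\label{e:block}
\Big\lVert\sum_{k\le l<k^+}\Delta_lF^k\Big\rVert_2\lessapprox\no{F^k}_2+M^{-6}.
\end{equation}
The symmetric estimate holds for $\Delta_l^*$ and $G^k=G_k-G_{k^-}$.

Expand $F_l$ and $G_l$ along the chain of $l$, and group the terms by the smaller index:
\[
\la{\Delta_lF_l,G_l}=\sum_{k:\,k\le l<k^+}\Big(\la{\Delta_lF^k,G_l-G_{k^-}}+\la{F_l-F_k,\Delta_l^*G^k}\Big).
\]
By \eqref{e:unif}, we may replace $F_l,G_l$ by $F,G$ on the left, and by $F_{k^+-1},G_{k^+-1}$ on the right. After summation in $l$, the error is $\lessapprox M^{-1}$. Then \eqref{e:block} gives
\begin{multline*}
\sum_l\la{\Delta_lF,G}\lessapprox M^{-1}+\sum_{k<N}\big(\no{F^k}_2+M^{-6}\big)\no{G_{k^+-1}-G_{k^-}}_2\\
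+\sum_{k<N}\no{F_{k^+-1}-F_k}_2\big(\no{G^k}_2+M^{-6}\big).
\end{multline*}
The Cauchy--Schwarz inequality and Lemma~\ref{l:reg} finish the proof. \qed

\section{Proof of Theorem~\ref{main}}\label{s:main}

From now on $C$ may depend on $d$ and the exponents, while $C_0$ is absolute.

\subsection*{Reduction to dyadic boxes}
For $1\le e\le d$, let $h^e$ be the function on $[0,1)^d$ that equals $1$ where the $e$th coordinate is below $\frac12$, and $-1$ elsewhere. With the normalization $\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$, its Fourier transform has no zero on
\[
\{\xi:|\xi|_\infty\le\tfrac12,\ |\xi_e|\ge\tfrac1{16}\}.
\]
Choose smooth $\chi_e$ supported in these sets with $\sum_{e}\sum_{\ell\in2^\Z}\chi_e(\ell\xi)=1$ for $\xi\ne0$. Define
\[
\widehat{\varphi_{\ell,e}}(\xi)=m(\xi/\ell)\,\chi_e(\xi)\,\widehat{h^e}(\xi)^{-4}.
\]
At most $CN$ values of $\ell$ give a nonzero function, and $|\varphi_{\ell,e}(y)|\le C(1+|y|)^{-\kappa}$. For $Q=I_0\times\dots\times I_3=y+[0,\ell)^{4d}$ let
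\[
\lambda^e_Q=\E_{x\in Q}\prod_jh^e\Big(\frac{x_j-y_j}\ell\Big)F_j(x_{\hat\jmath}).
\]
Then
\[
\Lambda_m=\sum_{e,\ell}\int\ell^{-d}\varphi_{\ell,e}\Big(\frac{y_0+\dots+y_3}\ell\Big)\lambda^e_{y+[0,\ell)^{4d}}\,dy .
\]
Write the integral as an average, over translations of the dyadic grid, of sums over the grid. Enlarge the set of scales so that their number, again called $N$, is a power of two. For $\Gamma\ge1$, let $\Q^\Gamma$ be the family of boxes at these scales, in a fixed translated grid, such that $\dist(0,I_0+\dots+I_3)\le\Gamma\ell$. We will prove that
\begin{equation}\label{e:dyadic}
\sum_{Q\in\Q^\Gamma}|I_0|^3|\lambda_Q^e|\le C\,\Gamma^{C_0d}(\log N)^{C_0}\prod_j\no{F_j}_{p_j}.
\end{equation}
If $\kappa>C_0d$, summation over dyadic $\Gamma$ then gives the theorem.

\subsection*{Proof of the dyadic estimate}
The range \eqref{e:range} is open. By linearization and multilinear interpolation \cite[Chapter~3]{ThB}, we may assume that $F_j$ is real with $|F_j|\le1_{E_j}$, and replace $\no{F_j}_{p_j}$ by $|E_j|^{1/p_j}$. The boxes of $\Q^\Gamma$ inside any one of them form, after rescaling, a thin family with $D\le C\Gamma^d$.

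Let $\delta_j(Q)$ be the density of $E_j$ in the face $Q_{\hat\jmath}$. Put $\delta(Q)=\min_j\delta_j(Q)$ and $\pi(Q)=\prod_j\delta_j(Q)^{1/p_j}$, so that $\delta(Q)\le\pi(Q)$. Let $\eta=\min_j1/p_j$ and $\sigma=N^{-1/\eta}$. We have $|\lambda_Q^e|\le\delta(Q)$, and $|\lambda_Q^e|\le\prod_j\delta_j(Q)^{1/3}$ by the Loomis--Whitney inequality. Thus
\[
|\lambda^e_Q|\le\delta(Q)^{1-3\eta}\prod_j\delta_j(Q)^\eta\le\delta(Q)^\eta\,\pi(Q).
\]
By H\"older's inequality at each scale, the boxes with $\delta(Q)\le\sigma$ contribute at most $D\prod_j|E_j|^{1/p_j}$ in total.

Call the other boxes heavy. There are finitely many. Let $\mathcal P$ be the set of maximal cubes among their faces $Q_{\hat0}$, and let $\mathcal T=\{Q\in\Q^\Gamma:Q_{\hat0}\in\mathcal P\}$. Every heavy box lies in a box of $\mathcal T$. In each $Q\in\mathcal T$ apply Proposition~\ref{p:local}, with $M$ comparable to $DN/\sigma$, and with the two functions of smallest density in the roles of $F$ and $G$. The geometric mean of these two densities is at most $\pi(Q)$, because all $p_j>2$. It is also at most $\delta(Q)^{1/2}$. So the boxes inside $Q$ contribute
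\[
\lessapprox|I_0|^3\big(\pi(Q)1_{\delta(Q)\ge\sigma^2}+\sigma\big).
\]
Each cube of $\mathcal P$ is the face of at most $D$ boxes of $\mathcal T$, and one of them is heavy. The terms $\sigma$ can therefore be absorbed in the others. By H\"older's inequality, it remains to show that
\begin{equation}\label{e:packing}
\sum_{Q\in\mathcal T:\ \delta_j(Q)\ge\sigma^2}|I_0|^3\,\delta_j(Q)\le C\,\Gamma^{4d}(\log N)\,|E_j| .
\end{equation}
Let $P'$ be a dyadic cube. The faces $Q_{\hat0}$ of the boxes $Q\in\mathcal T$ with $Q_{\hat\jmath}\subset P'$ lie in one cube of measure $C\Gamma^{3d}|P'|$. As the cubes of $\mathcal P$ are disjoint, these boxes satisfy $\sum|I_0|^3\le C\Gamma^{4d}|P'|$. Apply this to the maximal dyadic cubes in which $E_j$ has density above $2^{-i}$. It shows that the boxes with $2^{-i}<\delta_j(Q)\le2^{1-i}$ contribute at most $C\Gamma^{4d}|E_j|$ to \eqref{e:packing}. There are at most $C\log N$ relevant values of $i$. This proves \eqref{e:dyadic} and Theorem~\ref{main}. \qed

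\subsection*{Proof of Corollary~\ref{c:uniform}}
For $z\in X$ and $R>0$ put
\[
F_j^z(x_{\hat\jmath})=f_j\Big(\prod_{i\ne j}T_j^{x_i}T_i^{-x_i}z\Big)1_{[-R,R]^{3d}}(x_{\hat\jmath}).
\]
Apply Theorem~\ref{main}, integrate in $z$ and use H\"older's inequality. The right side is at most $CR^{3d}(\log N)^{C_0}\prod_j\no{f_j}_{p_j}$. By invariance of the measure, the left side is the form in \eqref{e:actions} with $K$ multiplied by the fourfold convolution $\omega_R$ of $1_{[-R,R]^d}$. The functions $R^{-3d}\omega_R$ converge boundedly to a positive constant, and $K$ is integrable. This gives \eqref{e:actions}.

For \eqref{e:carleson}, linearize the supremum by a measurable function $\xi(z)$, and test against $g_0g_3$ with $g_0,g_3\in L^{2p'}$. Work on $X\times\R^d$, with $T_0$ trivial and $T_3$ the translation in the new variable $y$. Take
\[
f_0(z,y)=g_0(z)e^{-i\xi(z)\cdot y},\qquad f_3(z,y)=g_3(z)e^{i\xi(z)\cdot y}.
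\]
Cut all four functions off to $|y|\le R$, apply \eqref{e:actions} with $p_0=p_3=2p'$, divide by $R^d$ and let $R\to\infty$. \qed

\subsection*{Proof of Corollary~\ref{c:lq}}
Apply Theorem~\ref{main} to a sum of $N$ of the symbols $\psi(2^k\cdot)$ with suitable unimodular coefficients. It follows that the $N$th largest of the numbers $|\Lambda_{\psi(2^k\cdot)}|$ is at most $CN^{-1}(\log2N)^{C_0}\prod_j\no{F_j}_{p_j}$. \qed

\subsection*{Proof of Corollary~\ref{c:higher}}
We use the Cauchy--Schwarz step of \cite{DKT} in dyadic form. Constants may now depend on $n$. The reduction to dyadic boxes is the same in every degree, with the weight $|I_0|^n$. Suppose that the analogue of \eqref{e:dyadic} holds in degree $n-1$, for all translated grids, with exponents $p_1,\dots,p_n$ and constant $\Gamma^C\mathsf S$. We show that it holds in degree $n$ with exponents $2,2p_1,\dots,2p_n$ and constant $C\Gamma^C(N\mathsf S)^{1/2}$.

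With suitable unimodular $\epsilon_Q$, the sum to be estimated is $\int F_0\sum_Q\Phi_Q$, where
\[
\Phi_Q=\epsilon_Q\Big(\prod_{j\ge1}h_{I_j}\Big)\E_{x_0\in I_0}\Big[h_{I_0}\prod_{j\ge1}F_j\Big].
\]
We have
\[
\Big\lVert\sum_Q\Phi_Q\Big\rVert_2^2\le2\sum_{Q'}\ \sum_{Q:\,Q_{\hat0}\subset Q'_{\hat0}}|\la{\Phi_Q,\Phi_{Q'}}| .
\]
Fix $Q'$ and the two integration variables $x_0'\in I_0'$ and $x_0\in C\Gamma I_0'$. The sum over the boxes $Q$ with $x_0\in I_0$ is a dyadic sum of degree $n-1$, near the hyperplane $x_1+\dots+x_n=-x_0$. Its inputs are $F_j(x_0,\cdot)\overline{F_j(x_0',\cdot)}$, restricted to the faces of $Q'_{\hat0}$. Each factor $h_{I_i'}$ is absorbed in an input with $j\ne i$. The hypothesis and H\"older's inequality bound the inner sum by
\[
C\Gamma^C\mathsf S\prod_{j\ge1}\no{F_j1_{(C\Gamma Q')_{\hat\jmath}}}_{2p_j}^2 .
\]
Sum over $Q'$ by H\"older's inequality at each of the $N$ scales. This proves the inductive step.

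Starting from \eqref{e:dyadic}, we obtain the constant $CN^{1-2^{3-n}}(\log N)^{C_0}$ for one tuple of exponents. Interpolation between its permutations gives the symmetric tuple. \qed

\end{document}
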